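\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.25cm]{geometry}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\e{\mathbf{e}}
\def\f{\mathbf{f}}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cB{\mathcal{B}}

\title{The Asymptotic Waste in Packing a Large Square by Unit Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the least area left uncovered when a square of sidelength $x$ is packed by unit squares is $\min\{2x\{x\},\,20(1-\{x\})^{2/5}(x/3)^{3/5}\}+o(x^{3/5})$.
\end{abstract}
\maketitle

Write $S(x)=[0,x]^2$, and let $W(x)$ be the least area of $S(x)$ that a packing by unit squares can leave uncovered. The axis-parallel packing gives $W(x)\le 2x\{x\}$, where $\{x\}$ is the fractional part of $x$.

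Erd\H{o}s and Graham \cite{EG} discovered in 1975 that tilting the squares gives $W(x)=O(x^{7/11})$. The exponent was lowered by Montgomery (see \cite{CG2}), by Chung and Graham \cite{CG1}, and by Wang, Dong and Li \cite{WDL}. The bound $O(x^{3/5})$ was announced in \cite{CG2}, with a proof that contains an error \cite{AB}. It was then established independently by McClenagan \cite{M} and Bui \cite{B1}. In the other direction, Roth and Vaughan \cite{RV} proved in 1978 that $W(n+\frac12)\gg n^{1/2}$ for integers $n$. We replace these bounds by an asymptotic formula.

\begin{theorem}\label{thm-main}
Let $C_*=20\cdot 3^{-3/5}=10.345\ldots$. As $x\to\infty$ through the real numbers,
\[W(x)=\min\left\{2x\{x\},\ C_*(1-\{x\})^{2/5}x^{3/5}\right\}+o(x^{3/5}).\]
\end{theorem}

In particular $W(x)\le (C_*+o(1))x^{3/5}$, and neither the exponent nor the constant can be lowered. For each fixed $0<t<1$ we have $W(n+t)\sim C_*(1-t)^{2/5}n^{3/5}$.

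The upper bound is proved in Section \ref{s-upper}. The reduction to trapezoids there goes back to \cite{EG}. Our building block is Bui's quadrilateral \cite{B1}, which contains McClenagan's second algorithm as a special case, and the idea of alternating two blocks so that their changes of slope cancel is McClenagan's \cite{M}. We only have to join the blocks without loss in the leading term.

Most of the work lies in the lower bound. In Section \ref{s-rows} we draw a net of curved rows and columns through an arbitrary packing. Following curves across the squares is an idea of Roth and Vaughan, and Lemma \ref{l-angle} is a form of their fundamental lemma (see also \cite{B2}). In Section \ref{s-cost} we find the sharp cost of a change of angle. Sections \ref{s-long} and \ref{s-short} treat the columns that do and do not hold more squares than in the axis-parallel packing, and Section \ref{s-proof} adds up the waste.

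\subsection*{Notation}
Constants implied by $O$, $\ll$ and $\asymp$ are absolute unless a subscript shows a dependence. We write $\|t\|$ for the distance from $t$ to $\Z$, and $\equiv$ for congruence modulo $1$. Points have coordinates $(X,Y)$, and $\e_\alpha=(\cos\alpha,\sin\alpha)$, $\f_\alpha=(-\sin\alpha,\cos\alpha)$. Throughout,
\[\delta=1-\{x\},\qquad u=(\delta/x)^{1/5},\qquad V=\delta^{2/5}x^{3/5}=xu^2=\delta u^{-3}.\]
The constant $C_*$ comes from the identity
\begin{equation}\label{eq-min}
\min_{\theta>0}\left(x\theta+8\sqrt2\,\delta\theta^{-3/2}\right)=\tfrac12C_*V,
\end{equation}
in which the minimum is attained at $\theta=288^{1/5}u^2$.

\section{Packing $S(x)$ with Alternating Blocks}\label{s-upper}
\subsection*{Setup}
Let $\theta\to0$, and let $T$ be the trapezoid $0\le Y\le h$, $0\le X\le b+Y\tan\theta$, where $2/\theta\le b\ll1/\theta$ and $h\ll\theta^{-2}$. We will pack $T$ with waste at most
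\begin{equation}\label{eq-trap}
(2\sqrt2+o(1))\,h\sqrt\theta+O(1/\theta).
\end{equation}
Put $m=\lfloor\theta^{-1}-\theta^{-2/3}\rfloor$. A block is built between a left wall $X=0$ and a right wall that leans outward by $\theta$. It stands on a floor $Y=X\tan\ph$, where $\ph$ has either sign and
\begin{equation}\label{eq-phi}
|\ph|=\sqrt{2\theta}\,\bigl(1+O(\theta^{3/8})\bigr).
\end{equation}
Let strip $j$ be the set $j\sec\ph\le Y-X\tan\ph\le(j+1)\sec\ph$. A stack of $m$ squares, lying in strip $j$ and pushed against the right wall, has least abscissa $\lambda+jd$, where
\[d=\frac{\sec\ph\tan\theta}{1-\tan\ph\tan\theta}=\theta+O(\theta^{3/2}).\]
We call $\lambda$ the \emph{clearance} of the floor, and assume that $0\le\lambda\ll\theta$.

\subsection*{Building a block}
Put $\kappa=(1-\cos\ph)/d=1+o(1)$ and $j_i=\lceil i\kappa\rceil$. For $0\le j<j_m$, place the above stack in strip $j$ and remove its leftmost $i=\lfloor j/\kappa\rfloor$ squares. The least abscissa of what remains exceeds $i$ by $\lambda+(j-i\kappa)d$, which is nonnegative and $O(\theta)$. The same computation shows that the lower edge of strip $j_i$ meets the right wall at an abscissa of at least $i$, and that this abscissa is $m+O(\sqrt\theta)$ when $i=m$.

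For $1\le i\le m$, stand a vertical stack of $N-j_i$ squares in $i-1\le X\le i$ on the lower edge of strip $j_i$. The integer $N$ is chosen below. There are no overlaps, since $j_i\le j$ exactly when $i\le\lfloor j/\kappa\rfloor$. Up to a term independent of $i$, the top of the $i$th vertical stack has height
\[i\tan\ph+j_i(\sec\ph-1)=i\tan\ph'+O(\theta),\qquad\text{where}\quad\tan\ph'=\tan\ph+\kappa(\sec\ph-1).\]
The ceiling of the block is the lowest line of slope $\tan\ph'$ above all these stacks.

\subsection*{Passing to the next block}
Continue the first vertical stack upward, so that $X=1$ becomes the left wall. Now reflect the coordinates in the bisector of the two walls. The ceiling becomes a floor of angle
\begin{equation}\label{eq-rec}
-(\ph'+\theta)=-\ph-\theta-\frac{\ph^4}{4\theta}+O(\theta^{3/2}).
\end{equation}
Its clearance is an affine function of $N$ with slope $(1+o(1))\theta$. At $N=j_m$ this function equals
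\[(m-1)\sec\ph'-m+O(\sqrt\theta)=-(1+o(1))\theta^{1/3}.\]
We take the least $N$ that makes the clearance nonnegative. Then the new clearance is $O(\theta)$, and $N-j_m\asymp\theta^{-2/3}$. Two applications of \eqref{eq-rec} change $\ph$ by only $O(\theta^{3/2})$. So if we start from $\ph=\sqrt{2\theta}$, then \eqref{eq-phi} persists for $2\theta^{-5/8}$ blocks.

\subsection*{Estimating the wasted space}
Each end of each of the $j_m+m$ stacks in a block wastes $\frac12|\ph|+O(\theta)$. The only other waste is a sliver to the right of $X=m$, of height $O(\theta^{-2/3})$ and width $O(\theta^{1/3})$. Thus a block has height $(1+o(1))/\theta$ and wastes $(2\sqrt2+o(1))\sqrt\theta$ per unit of height.

Cut $T$ horizontally into $O(1+h\theta^{13/8})$ pieces of height at most $\theta^{-13/8}$. In each piece, put vertical stacks along the left wall until the remaining width of the base is between $m-3$ and $m-2$. A floor of angle $\sqrt{2\theta}$ then has clearance zero at some height $\asymp1/\theta$. Starting there, build blocks for as long as they fit. The regions left at the bottom and the top have perimeter $O(1/\theta)$, and a square grid packs them with waste $O(1/\theta)$. This proves \eqref{eq-trap}.

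\subsection*{Packing $S(x)$}
Choose $\theta\sim\max(288^{1/5}u^2,x^{-1/2})$ so that $k=(\delta+\sin\theta)/(1-\cos\theta)$ is an integer. Put
\[h=k-\delta=k\cos\theta+\sin\theta=(2+o(1))\delta\theta^{-2}+O(1/\theta).\]
Then $x-h$ is a positive integer. Tile a corner square of this sidelength, leaving two rectangles of width $h$. Stacks of $k$ squares tilted by $\theta$ fit exactly across these rectangles and waste $\sin\theta$ per unit of length. Use them to fill each rectangle, except for a trapezoid of the above kind at each end. By \eqref{eq-trap} and \eqref{eq-min},
\begin{equation}\label{eq-upper}
W(x)\le(2+o(1))\left(x\theta+8\sqrt2\,\delta\theta^{-3/2}\right)+O(1/\theta)\le(C_*+o(1))V+O(x^{1/2}).
\end{equation}

\section{Rows and Columns}\label{s-rows}
\subsection*{Setup}
Fix an optimal packing. For the lower bound we may assume that $\delta\ge1/\log x$, so that $W(x)\ll V$. Fix a small $\ep>0$, put $L=\lceil\ep^{-8}\rceil$, and let $x\to\infty$. Terms written $o(\cdot)$ may depend on $\ep$.

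Draw the lines $X=j$ for integers $j\le x$ and $X=x+j$ for integers $j\ge0$, and the corresponding horizontal lines. Add to the packing every resulting cell outside $S(x)$ that is a unit square. We call these squares the \emph{frame}. Let $E$ be the uncovered part of $[-L^2,x+L^2]^2$, so that $|E|=W(x)+O(L^2)$. We only ever work within distance $O(L)$ of $S(x)$. Define
\[\omega(z)=\int_Ee^{-|z-\zeta|}\,d\zeta .\]
Then $\int\omega\ll V$ and $\omega(z')\le e^{|z-z'|}\omega(z)$, and the part of $E$ within distance $R$ of $z$ has area $O_R(\omega(z))$. The \emph{weight} $w$ of an arc is the integral of $\omega$ with respect to arclength. The \emph{weight} $\Omega$ of a region is its integral with respect to area.

A square $S$ has a centre $c_S$ and an angle $\ph_S\in(-\pi/4,\pi/4]$. Its sides parallel to $\e_{\ph_S}$ are \emph{horizontal}, and the other two are \emph{lateral}. At a point $z$ inside $S$ define the phases $P,Q\in\R/\Z$ by $z-c_S=P\e_{\ph_S}+Q\f_{\ph_S}$. Such points are \emph{covered}. At all other points put $P=Q=\frac12$. Every statement below has a transposed version, which we use freely.

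\subsection*{Estimating the angles}
\begin{lemma}\label{l-angle}
If $S$ and $S'$ are within distance $R$ of $z$, then $\operatorname{dist}(\ph_S-\ph_{S'},\frac\pi2\Z)\ll_R\omega(z)$.
\end{lemma}
\begin{proof}
Call this distance $t$, and suppose $t>0$. Choose an integer $n$ so that $v=(c_{S'}-c_S)/n$ has length $\asymp ct$, where $c=c(R)$ is small. Let $\zeta$ range over the rectangle centred at $c_S$ with sides $|v|$ along $v$ and $\frac12$ across it. The points $\zeta,\zeta+v,\dots,\zeta+nv$ lead from $S$ to $S'$ and visit $O_R(1)$ squares, each in a single run. So either one of them is uncovered, or two consecutive ones lie in squares whose angles differ by $\gg_Rt$ modulo $\pi/2$. In the second case these points are within $|v|$ of the boundaries of both squares, which confines them to a set of area $O_R(|v|^2/t)$. The translates of the rectangle are disjoint, so $|v|\ll_R\omega(z)+|v|^2/t$. For small $c$ this gives the lemma.
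\end{proof}

Let $\psi$ be the triangle wave of period $\pi/2$ with $\psi(t)=t$ for $|t|\le\pi/8$. Give each point the value $\psi(\ph_S)$, where $S$ is a nearest square, and convolve with a fixed smooth probability density supported in the unit disc. Call the result $a$. It vanishes at distance $2$ or more from $S(x)$, and by Lemma \ref{l-angle},
\[|a|\le\pi/8,\qquad|\nabla a|\ll\omega .\]
The integral curves of $\e_a$ are \emph{rows}, and those of $\f_a$ are \emph{columns}. Each row meets each column once, at a right angle. A \emph{box} is a region bounded by two rows and two columns. A column is \emph{full} if it runs from $Y=-4L$ to $Y=x+4L$. On both of these lines $a=0$ and $Q\equiv\frac12$. We record four consequences of the gradient bound.

\begin{enumerate}
\item[(a)] Along an arc of weight $w$, the total variation of $a$ is $O(w)$.
\item[(b)] Opposite sides of a box of weight $\Omega$ differ in length by $O(\Omega)$. This is Green's theorem for $\e_a$ and $\f_a$.
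\item[(c)] Index the columns of a box by arclength $\xi$ along a row, and let $w(\xi)$ be their weights. Then $\int\min(w(\xi),1)\,d\xi\ll\Omega$. Indeed, the spacing of the columns changes at logarithmic rate $O(\omega)$, so it stays $\asymp1$ until weight $1$ has accumulated.
\item[(d)] For a row arc $\rho$ let $F(\rho)=\int_\rho(1-\cos a)\,ds=\int_\rho(\sec a-1)\,dX$. This is its length minus its horizontal extent. If $|a|\le r$ on two row arcs over the same $X$-interval, and the region between them has weight $\Omega$, then $|F(\rho)-F(\rho')|\ll r\Omega$. To see this, integrate $\nabla a$ along vertical segments.
\end{enumerate}

Call an arc of length at least $1$, or a box with sides at least $1$, \emph{tame} if it has weight $o(1)$ and is joined to the frame by a path of weight $o(1)$. By Lemma \ref{l-angle} the squares near it have angle $o(1)$. Hence $\ph_S=a(z)+O_R(\omega(z))$ whenever $S$ is within distance $R$ of one of its points $z$. By Gr\"onwall's inequality, the columns at bounded distance from a tame column arc of weight $w$ keep their spacing up to a factor $1+O(w)$ and have weights $\asymp w$. With (c), this shows that every row and column of a tame box has weight $O(\Omega)$.

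\subsection*{Estimating the phases}
\begin{lemma}\label{l-phase}
Index the columns at bounded distance from a tame column arc of weight $w$ by arclength $\xi$ along a row, and let $g(\xi)$ be their uncovered lengths. Then $\int g\,d\xi\ll w$, and the columns that meet a lateral side have measure $O(w)$. Along any other of these columns, the change in $Q$ is congruent to the covered length travelled, up to $O(w^2)$.
\end{lemma}
\begin{proof}
The first claim follows from Fubini's theorem. A lateral side of $S$ makes an angle $O(\omega(c_S))$ with the columns, so those that meet it have measure $O(\omega(c_S))$. These quantities sum to $O(w)$. Finally, $Q$ is continuous modulo $1$ across horizontal sides, and inside $S$ it grows at rate $\cos(a-\ph_S)=1+O(\omega^2)$.
\end{proof}

Call a tame column arc \emph{clean} if it meets no lateral side and has $g\le C_0w$. If the absolute constant $C_0$ is large, clean columns fill at least half of each $\xi$-interval of length $\frac1{10}$ in Lemma \ref{l-phase}. On a clean column, $Q$ minus arclength is constant up to $O(w)$.

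\subsection*{Estimating the shear}
The next lemma says that the rows and the columns cannot both slide.

\begin{lemma}\label{l-shear}
In a tame box of weight $\Omega$, index the columns by arclength $\xi$ along the bottom side and the rows by arclength $s$ along the left side. Let $A$ and $B$ be the diameters in $\R/\Z$ of the sets of values of $P-\xi$ and of $Q-s$ at covered points. Then $AB\ll\Omega$.
\end{lemma}
\begin{proof}
We may use a margin of width $2$ around the box, as this has weight $O(\Omega)$. By (b), $\xi$ and $s$ measure arclength along every row and column up to an additive $O(\Omega)$. So, up to $O(\Omega)$, both functions are constant on each square, $P-\xi$ is constant on clean rows, and $Q-s$ is constant on clean columns.

We may assume that $B/\Omega$ is large. Choose clean columns $\gamma,\gamma'$ on which the values of $Q-s$ differ by at least $3B/4$. The squares that they cross mark out two interlacing sequences of intervals on the $s$-axis. These overlap in consecutive intervals $I_1,I_2,\dots$, each of length at least $B/2$. Let $w_j$ be the weight of a row across the box through $I_j$, so that $\sum w_j\ll\Omega$. Lemma \ref{l-phase}, applied to rows, gives $s_j\in I_j$ with
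\[P(\gamma'(s_j))-P(\gamma(s_j))\equiv\ell_j+O(w_j/B),\]
where $\ell_j$ is the signed length of the row between these points. By (b), $|\ell_{j+1}-\ell_j|\ll w_j$. Between $s_j$ and $s_{j+1}$ one of the two columns stays in a single square, and on it $P$ changes by $O(w_j)$. So on the other, $P$ changes by $O(w_j/B)$. Summing over $j$, we see that $P$ is constant on the covered part of $\gamma$ up to $O(\Omega/B)$. Every square is joined to a covered point of $\gamma$ by a clean row, so $A\ll\Omega/B$.
\end{proof}

We also need a local version. Taking maxima over squares $S,S'$ within distance $3L$ of $z$, put
\[\Delta(z)=\max|\ph_S-a(z)|,\quad A(z)=\max\|(c_S-c_{S'})\cdot\e_{a(z)}\|,\quad B(z)=\max\|(c_S-c_{S'})\cdot\f_{a(z)}\|.\]
Let $z$ lie on a tame arc. In a box of size $10L$ around $z$, the coordinates $\xi,s$ agree with Euclidean ones up to $O_L(\omega(z))$. Hence
\begin{equation}\label{eq-local}
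\Delta(z)\ll_L\omega(z),\qquad A(z)B(z)\ll_L\omega(z).
\end{equation}
On the lines $Y=-4L$ and $Y=x+4L$ we have $\Delta=B=0$.

\section{The Cost of a Change of Angle}\label{s-cost}
\subsection*{Setup}
Let $E_1$ be the set of points of $E$ that are within $\ep^2$ of a horizontal side but not within $\ep^2$ of a lateral side. Define $E_2$ with the roles reversed, so that $E_1\cap E_2=\emptyset$. A \emph{column tube} is a box crossed by a row arc of length $L$ and by a column arc of length at least $L/4$. The \emph{cost} of a column tube $\cT$ is
\[\mu(\cT)=|E_1\cap\cT|+C_1\ep\,\Omega(\cT),\]
where $C_1$ is a large absolute constant. Row tubes are defined by transposition, and their cost uses $E_2$.

\begin{lemma}\label{l-cost}
Let $\cT$ be a tame column tube of weight $\Omega$, and let $z_0$ lie on its bottom or top side. Put $\alpha=a(z_0)$, and suppose that $\nu=\Delta(z_0)+B(z_0)=o(1)$.
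\begin{enumerate}
\item[(i)] For every $z\in\cT$ we have $L|a(z)-\alpha|\ll B(z)+\Omega/L+O_L(\nu)$.
\item[(ii)] If $r\le4$ and $z_1,\dots,z_r\in\cT$ lie on rows successively farther from $z_0$, then
\[\mu(\cT)\ge\frac L2\sum_{i=1}^r\Bigl||a(z_i)-\alpha|-|a(z_{i-1})-\alpha|\Bigr|-O_L\Bigl(\nu+\sum_{i=1}^r\Delta(z_i)\Bigr).\]
\end{enumerate}
\end{lemma}

The proof occupies the rest of this section. Suppose that $z_0$ is on the bottom side, and rotate so that $\alpha=0$. Put $\eta=\nu+\Omega$ and $\tau=\nu+\Omega^2$, so that $\eta^2\ll\tau$.

\subsection*{Finding the layers}
Let $\Gamma(\xi,s)$ be the point at arclength $s$ up the column that starts at arclength $\xi$ along the bottom side. Let $w(\xi)$ be the weight of this column. Then $\int w\,d\xi\ll\Omega$. We have $|a|\le\nu$ on the bottom side, and so $|a|\ll\nu+w(\xi)$ on column $\xi$. Integrating the equation $\partial_s\partial_\xi\Gamma=-(\nabla a\cdot\partial_\xi\Gamma)\e_a$ gives
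\[\partial_\xi\Gamma=(1+O(\eta),\,O(\tau)),\qquad\partial_s\Gamma=(O(\eta),\,1+O(\tau)).\]
Over distances $O(L)$, therefore, $\xi$ measures $X$ up to $O_L(\eta)$, and $s$ measures $Y$ up to $O_L(\tau)$.

By the definition of $\nu$, there is a constant $q$ such that $Q\equiv s-q+O_L(\tau)$ at all covered points with $0\le s\le1$. Let $S$ have centre $\Gamma(\xi_S,s_S)$ with $1\le\xi_S\le L-2$. Follow a clean column with $|\xi-\xi_S|\le\frac1{10}$ from such a point to $\Gamma(\xi,s_S)\in S$, where $Q\equiv O(|\ph_S|)+O_L(\tau)$. We obtain
\begin{equation}\label{eq-layer}
\ph_S=O(w(\xi_S)+\nu),\qquad s_S=q+k+O(w(\xi_S))+O_L(\tau)
\end{equation}
for some integer $k$. We say that $S$ is in \emph{layer} $k$. The squares do not overlap and the uncovered area is $O(\Omega)$. So in each layer the numbers $\xi_S$ are, up to $O_L(\eta)$, consecutive terms of a progression $t_k+\Z$ that runs across the tube.

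To prove (i), take two squares in one layer next to $z$, with $\xi_S$ near the first and the last quarter of $[0,L]$ respectively, and with $w(\xi_S)\ll\Omega/L$. By \eqref{eq-layer} their centres differ by a vector $(d,d')$ with $d\asymp L$ and $|d'|\ll\Omega/L+O_L(\tau)$. The number $|d\sin a(z)-d'\cos a(z)|$ is $o(1)$, so it is at most $B(z)$. Since $\Omega^2=o(\Omega)$, this gives (i).

\subsection*{Estimating the gap between two layers}
Choose $\xi_0\in[\ep L,2\ep L]$ and $\xi_1\in[L-2\ep L,L-\ep L]$ with $w(\xi_0),w(\xi_1)\ll\Omega/(\ep L)$. Put $\sigma=\Omega/(\ep L)+C_L\nu$, with $C_L$ so large that the errors $O_L(\tau)$ below are $O(\sigma)$. To a square $S$ in layer $k$ attach the unit interval whose midpoint $\xi'$ is the point of $t_k+\Z$ nearest to $\xi_S$. On this interval put
\[p_k(\xi)=\ph_S,\qquad H_k(\xi)=s_S-q-k+\ph_S(\xi-\xi').\]
The horizontal sides of $S$ are then given by $s=q+k\pm\frac12+H_k(\xi)+O_L(\tau)$. By \eqref{eq-layer}, $p_k$ and $H_k$ are $O(\sigma)$ at bounded distance from $\xi_0$ and $\xi_1$. All integrals below are over $[\xi_0,\xi_1]$. Put
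\[\Phi_k=\int p_k\,d\xi,\qquad\Psi_k=\max(|\Phi_k|,\,C_2\sigma/\ep),\]
where $C_2$ is a large absolute constant. Let $\Omega_k$ be the weight of the part of $\cT$ with $q+k\le s\le q+k+1$, and let $G_k$ be the area of $E_1$ in that part. We claim that
\begin{equation}\label{eq-gap}
G_k\ge\tfrac12|\Psi_{k+1}-\Psi_k|-O(\ep\Omega_k).
\end{equation}
Let $t$ be the fractional part of $t_{k+1}-t_k$.

Suppose first that $\|t\|\le\ep$. Pair each square $S$ of layer $k$ with the square $S'$ just above it. The gap over the middle $1-4\ep$ of the top side of $S$ is a trapezoid contained in $E_1$. Its area is at least $\frac12(1-4\ep)^2|\ph_{S'}-\ph_S|$. By Lemma \ref{l-angle}, summing over the pairs that meet $[\xi_0,\xi_1]$,
\[\sum|\ph_{S'}-\ph_S|\ll\Omega_k,\qquad\int|p_{k+1}-p_k|\,d\xi\le\sum|\ph_{S'}-\ph_S|+O(\ep\Omega_k).\]
This gives \eqref{eq-gap}.

Now suppose that $\ep<t<1-\ep$. The function $H_{k+1}-H_k$ is linear on pieces of length at least $\ep$, and its values and slopes are $O_L(\eta)$. At distance more than $O_L(\eta)$ from the ends of a piece, it equals the height of the gap between the layers up to $O_L(\tau)$. Hence it is at least $-O_L(\tau)$ on the whole piece. The gap lies in $E_1$ except within $2\ep^2$ of the ends of the pieces, so
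\[G_k\ge\int(H_{k+1}-H_k)\,d\xi-O(\ep\Omega_k+\sigma).\]
The left endpoint of an interval $I$ of layer $k+1$ lies at position $t$ in an interval $I'$ of layer $k$. Comparing $H_{k+1}$ with $H_k$ at that point gives
\[\operatorname{mean}_IH_{k+1}-\tfrac12p_{k+1}|_I\ \ge\ \operatorname{mean}_{I'}H_k+(t-\tfrac12)p_k|_{I'}-O_L(\tau).\]
The right endpoint gives a similar inequality, with $+\frac12p_{k+1}|_I$ on the left. Sum either inequality over $I$. The intervals at the ends contribute $O(\sigma)$, and so
\[\int(H_{k+1}-H_k)\,d\xi\ge\tfrac12|\Phi_{k+1}|-(\tfrac12-\ep)|\Phi_k|-O(\sigma).\]
If $\Psi_{k+1}>\Psi_k$, the right side is at least $\frac12(\Psi_{k+1}-\Psi_k)+\ep\Psi_k-O(\sigma)$. Since $\ep\Psi_k\ge C_2\sigma$, this gives \eqref{eq-gap}. If $\Psi_{k+1}<\Psi_k$, we use the endpoints of the intervals of layer $k$ in the same way. If the two are equal, there is nothing to prove.

Finally, let layer $k$ be within distance $3$ of $z_i$. Then $\Phi_k=(\xi_1-\xi_0)a(z_i)+O_L(\Delta(z_i))$. Applying \eqref{eq-layer} to a square with $w(\xi_S)\ll\Omega/L$ gives $L|a(z_i)|\ll\Omega+O_L(\nu+\Delta(z_i))$. Therefore
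\[\Psi_k=L|a(z_i)|+O(\ep\Omega)+O_L(\nu+\Delta(z_i)).\]
Choose such layers inside $\cT$, in order, for $i=0,\dots,r$, and sum \eqref{eq-gap} between them. This proves (ii) if $C_1$ is large enough. \qed

\subsection*{Summary}
In a tube with one flat end, a turn away from or back to the angle of that end costs half the turn per unit of width. We also note the case of (i) in which $z_0$ lies on $Y=-4L$. If $z$ lies in a full column tube of weight $\Omega\le u^{1/2}$, then
\begin{equation}\label{eq-wall}
L|a(z)|\ll B(z)+\Omega/L.
\end{equation}
The same holds for full row tubes, with $A(z)$ in place of $B(z)$.

\section{The Long Slabs}\label{s-long}
\subsection*{Setup}
Fix multiples $K\sim u^{-3/2}$ and $\Lambda\sim u^{-7/4}$ of $L$. Cut $[0,x]\times\{-4L\}$ into intervals of length $\Lambda$, ignoring the remainder. The full columns through such an interval form a box, which we call a \emph{column slab} if its weight is at most $\Lambda u^2/\ep\ll u^{1/4}/\ep$. Cut each slab into full tubes with bases of length $L$, and call such a tube \emph{light} if its weight is at most $Lu^2/\ep$. Since the total weight is $O(xu^2)$, the light tubes have total width $(1-O(\ep))x$.

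A clean full column has length $\equiv O(w)$. By (b), the lengths of all columns in a slab are therefore within $o(1)$ of a single integer, which is at least $\lfloor x\rfloor+8L$. The slab is \emph{short} if this integer equals $\lfloor x\rfloor+8L$, and \emph{long} otherwise. Let $\gamma$ be a full column in a short slab, or at bounded distance from one. Comparing it with a clean neighbour gives
\begin{equation}\label{eq-short}
\{x\}+F(\gamma)\ll w(\gamma).
\end{equation}
In particular, the integral of $a^2$ over all short slabs is $O(V)$.

\begin{proposition}\label{p-long}
Let $x_1$ be the total width of the long column slabs. There is a family of tubes with total cost at least $\frac12C_*u^2x_1-O(\ep V)$, consisting of
\begin{enumerate}
\item light column tubes in long slabs;
\item full row tubes of weight at most $Lu/\ep$ that share no row with a light row tube or a short row slab;
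\item column tubes that share no column with a short column slab or with any full column tube of weight at most $Lu/\ep$.
\end{enumerate}
Tubes of the same kind have disjoint interiors.
\end{proposition}

We take all tubes of the first kind. Let $L\theta$ be the least cost among them. If there are none, or if $\theta\ge\frac12C_*u^2$, we are done. So assume that $\theta\ll u^2$. These tubes then cost at least $x_1\theta-O(\ep V)$ in total.

Choose a clean full column $\gamma$ in the cheapest tube. Choose another, $\gamma'$, in the same slab at distance $\asymp\Lambda$. By (c), we can take both to have weight $O(u^2/\ep)$. Thus $|a|\ll u^2/\ep$ on both. As the slab is long, $F(\gamma)\ge\delta-O(u^2/\ep)$, and so
\begin{equation}\label{eq-mass}
\int_\gamma a^2\,ds\ge(2-o(1))\delta.
\end{equation}

\subsection*{Steady points}
For $z\in\gamma$, let $J_z$ be the arc of $\gamma$ of length $4K$ centred at $z$. Let $\cS_z$ be the box between $\gamma$ and $\gamma'$ with side $J_z$, and write $t=|a(z)|$. Call $z$ \emph{steady} if $J_z$ exists and
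\[t\ge\ep u^{5/2},\qquad\Omega(\cS_z)\le t^2u^{-7/4}.\]
We have $\int_\gamma\Omega(\cS_z)\,ds\ll Ku^{1/4}/\ep$ and $xu^5=\delta$. So the points that are not steady contribute $O(\ep^2\delta)+O_L(u^{1/2})$ to \eqref{eq-mass}.

Let $z$ be steady. Then $\Omega(\cS_z)=o(t)$, so $\omega=o(t)$ and $a=(1+o(1))a(z)$ throughout $\cS_z$. Apply Lemma \ref{l-cost}(ii) to the cheapest tube, with $z_0$ at its bottom, $z_1=z$, and $z_2$ at its top. This gives
\begin{equation}\label{eq-max}
|a(z)|\le(1+o(1))\theta.
\end{equation}
Next take a row across $\cS_z$ with both ends covered. The heights of its ends differ by $\asymp\Lambda t$. This quantity is $o(1)$, but is much larger than $u^2/\ep$. By (d), the lengths of $\gamma$ and $\gamma'$ below these ends also differ by $\asymp\Lambda t$. The columns are clean, so the same is true of the values of $Q$ at the two ends. Thus $B\gg\Lambda t$ in Lemma \ref{l-shear}, and hence $P$ is constant up to $O(t)$ on the covered part of $J_z$.

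For a full row $\rho$, let $F^-(\rho)$ and $F^+(\rho)$ be the values of $F$ on its parts to the left and right of $\gamma$. Let $\rho,\rho'$ be clean full rows of weight at most $r=o(Kt)$ through covered points of $J_z$, with $\rho'$ at arclength $d$ above $\rho$. The abscissa of $\gamma$ changes by $-(1+o(1))d\,a(z)$ between these points. On the other hand, the left parts of $\rho$ and $\rho'$ have congruent lengths up to $O(r+t)$, and so do the right parts. Hence
\begin{equation}\label{eq-gain}
F^\pm(\rho')-F^\pm(\rho)\equiv\mp\,d\,a(z)+o(Kt).
\end{equation}
If the region between the two rows has weight $\Omega$, then (d) shows that the left side is $O(r\Omega)+o(Kt)$. In particular, \eqref{eq-gain} is an equality of real numbers when $r\Omega=o(1)$.

\subsection*{Discarding small angles}
For steady $z$, we claim that the full rows through $J_z$ fill a region of weight $\gg K\sqrt t$. Suppose that this weight is at most $cK\sqrt t$. By (c), we can choose $\rho,\rho'$ through the first and last quarters of $J_z$ with $r\ll c\sqrt t=o(Kt)$. Then \eqref{eq-gain} gives $Kt\ll c^2Kt+o(Kt)$, which is false for small $c$.

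It follows that the steady points with $t\le|a|<2t$ have total length $O(V/\sqrt t)$. They contribute $O(Vt^{3/2})$ to \eqref{eq-mass}. Summing over dyadic $t$, the steady points with $|a|<\ep u^2$ contribute $O(\ep^{3/2}\delta)$.

Cut $\gamma$ into arcs of length $L$, and let $\cR_m$ be the full row tube through the $m$th arc. Put $D=K/L$. Call $m$ \emph{good} if
\begin{itemize}
\item each of $\cR_{m-D}$, $\cR_m$, $\cR_{m+D}$ has weight at most $Lu/\ep$;
\item the tubes $\cR_{m-D},\dots,\cR_{m+D}$ have total weight at most $Ku/\ep$;
\item the $m$th arc contains a steady point at which $a$ takes a value $\theta_m$ with $|\theta_m|\ge\ep u^2$.
\end{itemize}
The arcs that fail one of the first two conditions have total length $O(\ep V/u)$. By \eqref{eq-max}, their steady points contribute $O(\ep Vu^3)=O(\ep\delta)$ to \eqref{eq-mass}. Therefore $\sum_{m\text{ good}}L\theta_m^2\ge(2-O(\ep))\delta$. Using \eqref{eq-max} again,
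\begin{equation}\label{eq-good}
\sum_{m\text{ good}}L|\theta_m|^{1/2}\ge(2-O(\ep))\,\delta\theta^{-3/2}.
\end{equation}

In each $\cR_m$ of weight at most $Lu/\ep$, fix a clean row $\rho_m$ of weight $O(u/\ep)$ through a covered point in the middle third of the arc. On this row $|a|\ll u/\ep$. If $z$ lies in such a tube and $|a(z)|\ge\ep^4u$, then the row version of \eqref{eq-wall} gives $A(z)\ge u$. So by \eqref{eq-local},
\begin{equation}\label{eq-flat}
B(z)\ll_L\omega(z)/u.
\end{equation}

\subsection*{Finding the active tubes}
Fix a good $m$ and a side $\pm$ of $\gamma$, and put $m^*=m\pm D\operatorname{sgn}\theta_m$. By \eqref{eq-gain},
\[F^\pm(\rho_m)-F^\pm(\rho_{m^*})=(1+o(1))K|\theta_m|.\]
Starting at $\gamma$, cut this side of $\rho_m$ into arcs of length $L$. The remainder lies where $a=0$ and can be ignored. The columns from these arcs to $\rho_{m^*}$ form tubes $\cU$ of total weight at most $Ku/\ep$. Call the end of $\cU$ on $\rho_m$ its \emph{head} and the other end its \emph{foot}. Let $\alpha$ and $\beta$ be the values of $a$ at the midpoints of the head and the foot, and let $\omega_\cU$ be the sum of the values of $\omega$ there.

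By (b), the foot has length $L+O(\Omega(\cU))$. On both rows, $1-\cos a$ has size and total variation $O_L(u^2)$. Hence
\begin{equation}\label{eq-sum}
\sum_\cU L(\cos\beta-\cos\alpha)=(1+o(1))K|\theta_m|.
\end{equation}
Each term is $O_L(u^2)$, and is at most $L|\alpha||\alpha-\beta|$. We now remove three classes of terms.

First, remove the tubes of weight greater than $u^{1/2}$. The others are tame and satisfy $\sum\omega_\cU\ll_Lu$. Among them, also remove those with $\omega_\cU>u^{9/4}$. We have removed $O_L(Ku^{1/2}+u^{-5/4})=o(K)$ terms, which contribute $o(Ku^2)$.

Second, remove the tubes with $|\alpha|\le\ep^3u$. Following a column of weight $O(\Omega(\cU)/L)$ shows that $L|\alpha-\beta|\ll\Omega(\cU)+O_L(\omega_\cU)$. So these terms contribute at most $O(\ep^2Ku^2)$.

Third, remove the remaining tubes with $|\beta|\ge\ep^4u$. For these, \eqref{eq-flat} holds at both midpoints, and Lemma \ref{l-cost}(i) gives
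\[L|\alpha-\beta|\ll\Omega(\cU)/L+O_L(\omega_\cU/u).\]
So these terms contribute at most $O(Ku^2/(\ep^2L))+O_L(u)=O(\ep^2Ku^2)$.

Call the surviving tubes \emph{active}. They have $|\alpha|>\ep^3u$ and $|\beta|<\ep^4u$. Along each of their ends, $a$ varies by $o(u)$ and $\Delta=o(u)$. Along the head, \eqref{eq-flat} also gives $B=o(u)$. Since $|\theta_m|\ge\ep u^2$, equation \eqref{eq-sum} shows that $\sum_{\text{active}}L\alpha^2\ge(2-O(\ep))K|\theta_m|$. Let $M_m^\pm$ be the largest $|\alpha|$ among the active tubes. Then
\begin{equation}\label{eq-active}
\sum_{\text{active}}L|\alpha|\ge(2-O(\ep))\frac{K|\theta_m|}{M_m^\pm}.
\end{equation}

\subsection*{Tubes of the second kind}
We take the tubes $\cR_m$ with $m$ good. Along $\rho_m$, the function $|a|$ takes the values $0$, $M_m^-$, $O(u^2)$, $M_m^+$, $0$ in this order, at points where $\Delta=o(u)$. By Lemma \ref{l-cost}(ii),
\begin{equation}\label{eq-second}
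\mu(\cR_m)\ge(1-o(1))L(M_m^-+M_m^+).
\end{equation}
Every row of $\cR_m$ passes within $2L$ of the head of an active tube, and has $|a|\ge\ep^3u/2$ there. So it is not in a light row tube, where $|a|\ll_Lu^2$. Every such row also has weight $O_L(u)$, and by (b) it has $F\ge F(\rho_m)-O_L(u)\gg\ep u^{1/2}$. So by \eqref{eq-short} it is not in a short row slab.

\subsection*{Tubes of the third kind}
By \eqref{eq-wall}, a full column tube that contains a point of the head of an active tube has weight
\begin{equation}\label{eq-heavy}
\Omega\gg L^2\ep^3u.
\end{equation}
This is larger than $Lu/\ep$.

Now restrict attention to the good $m$ in one residue class modulo $D$. The total variation of $a$ on $\gamma$ is $O(u^2/\ep)$, so these indices fall into $O(\ep^{-2})$ successive runs on which $\theta_m$ has constant sign. By steadiness, indices with opposite signs differ by at least $2D$. Therefore the regions spanned by the active tubes of different runs do not overlap.

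Fix a run and a side of $\gamma$. All its active tubes point the same way. Prolong each one beyond its head until it first meets, in an arc of positive length, the foot of another of these tubes. If this never happens, call the tube \emph{lost} and do not prolong it. By construction, the active tubes and the prolongations have disjoint interiors.

The values of $|a|$ on heads and on feet are separated. So a prolongation ends on a different row $\rho_{m'}$, and has length at least $L/4$. Apply Lemma \ref{l-cost}(ii) with $z_0$ on the head and $z_1$ on the appropriate foot. It shows that an active tube and its prolongation each cost at least $(\frac12-O(\ep))L|\alpha|$. If the prolongation has weight greater than $u^{1/2}$, this bound follows directly from the definition of cost instead.

The lost tubes of one run and side extend to full column tubes with disjoint interiors. By \eqref{eq-heavy}, the residue class has $O(V/(L^2\ep^5u))$ lost tubes. The sum of $L|\alpha|$ over them is $O(V/(L\ep^6))=O(\ep V)$. We discard them.

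We also discard each active tube whose head meets a short column slab, together with its prolongation. By \eqref{eq-short}, the points of the short slabs with $|a|\ge\ep^4u$ have total area $O_L(V/u^2)$. Each such head has area $\gg1$ of this set within distance $1$, and these neighbourhoods have bounded overlap. So the sum of $L|\alpha|$ over these tubes, for all residue classes together, is $O_L(V/u)=o(DV)$.

The tubes that remain are of the third kind. Average \eqref{eq-active} over the $D=K/L$ residue classes. For some class, the remaining tubes have total cost at least
\begin{equation}\label{eq-third}
(2-O(\ep))\sum_{m\text{ good}}\sum_\pm\frac{L|\theta_m|}{M_m^\pm}-O(\ep V).
\end{equation}

\subsection*{Estimating the total cost}
Add \eqref{eq-second} and \eqref{eq-third}, and use the inequality $M+2|\theta_m|/M\ge2\sqrt{2|\theta_m|}$ on each side of $\gamma$. By \eqref{eq-good}, the three kinds of tubes together cost at least
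\[x_1\theta+(8\sqrt2-O(\ep))\,\delta\theta^{-3/2}-O(\ep V).\]
Since $x_1\le x$, equation \eqref{eq-min} shows that this is at least $\frac12C_*Vx_1/x-O(\ep V)$. This proves Proposition \ref{p-long}. \qed

\section{The Short Slabs}\label{s-short}
\subsection*{Setup}
By \eqref{eq-short}, short slabs exist only if $\{x\}\ll u^2/\ep$. Using (c), trim at most $\ep\Lambda$ from each side of each short column slab, so that its boundary columns have weight $O_L(u^2)$. Put $\eta=u^{1/5}$. The \emph{zone} of a trimmed slab is the set of its points with $\|Y\|\le\eta$. Treat short row slabs in the same way, with $X$ in place of $Y$.

\begin{proposition}\label{p-short}
The zones of column slabs do not meet $E_2$, and those of row slabs do not meet $E_1$. If the short column and row slabs have total widths $x_2$ and $x_2'$ before trimming, then the part of $E$ in the union of all zones has area at least $(1-2\ep)\{x\}(x_2+x_2')-o(V)$.
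\end{proposition}

Let $S$ be at bounded distance from a short column slab, and let $w$ be the weight of the full column through $c_S$. Following a clean neighbour of this column and using \eqref{eq-short}, we find that
\begin{equation}\label{eq-height}
|\ph_S|+\|Y(c_S)-\tfrac12\|\ll w\ll_Lu^{1/4}.
\end{equation}
The uncovered area nearby is $o(1)$, so every point of the zone is within $o(1)$ of a horizontal side. This proves the first assertion.

\subsection*{Estimating the waste in one zone}
Let $\cB$ be a trimmed column slab with width $\Lambda'$ and zone $Z$. By Lemma \ref{l-phase}, in each unit interval all but a proportion $u^{1/40}$ of the columns meet no lateral side and have uncovered length $g\ll wu^{-1/40}=o(\eta)$. Such a column crosses exactly $\lfloor x\rfloor+8L$ squares, so $g=\{x\}+F+O(w^2)$. All its uncovered points lie in $Z$. Integrate over these columns, using \eqref{eq-short} to account for the omitted ones. This gives
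\begin{equation}\label{eq-zone}
|E\cap Z|\ge\Lambda'\{x\}+\frac12\int_\cB a^2-o(\Omega(\cB)).
\end{equation}

\subsection*{Estimating the waste common to two zones}
Let $\cB'$ be a trimmed row slab with zone $Z'$, and let $\cR=\cB\cap\cB'$ have weight $\Omega$. We claim that
\begin{equation}\label{eq-common}
|E\cap Z\cap Z'|\le(1+o(1))\int_\cR a^2+O(\eta\Omega)+O_L(u^{15/4}).
\end{equation}
The sides of $\cR$ are within $O_L(u^{1/4})$ of axis-parallel segments. Take the smallest lattice rectangle that contains the $1$-neighbourhood of $\cR$. By \eqref{eq-height} and its transpose, each of its cells is occupied, up to an error $o(\eta)$, by one square. Write $c_{ij}$ and $\ph_{ij}$ for the centres and angles of these squares, where $0\le i\le n$, $0\le j\le n'$ and $n,n'\asymp\Lambda$. Put $\omega_{ij}=\omega(c_{ij})$, so that $\sum\omega_{ij}\ll\Omega$.

The gaps between adjacent squares have width $O(\omega_{ij})$. With $\e=\e_{\ph_{ij}}$ and $\f=\f_{\ph_{ij}}$, we may therefore write
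\[c_{i+1,j}-c_{ij}=(1+O(\omega_{ij}))\e+b_{ij}\f,\qquad c_{i,j+1}-c_{ij}=(1+O(\omega_{ij}))\f+d_{ij}\e.\]
Comparing the two routes from $c_{ij}$ to $c_{i+1,j+1}$ gives
\begin{equation}\label{eq-persist}
b_{i,j+1}=b_{ij}+O(\omega_{ij}),\qquad d_{i+1,j}=d_{ij}+O(\omega_{ij}).
\end{equation}
Consider the four squares around a lattice point. After motions of size $O(\omega_{ij})$ they are parallel, and their inner corners are at $0$, $b_{ij}\f$, $d_{ij}\e$ and $b_{ij}\f+d_{ij}\e$ relative to one of them. The rectangle with these vertices is then a hole if $b_{ij}d_{ij}<0$, and is covered twice if $b_{ij}d_{ij}>0$. So in the original packing, the square of side $2\eta$ around the lattice point has uncovered area $-b_{ij}d_{ij}+O(\eta\omega_{ij})$. These small squares cover $Z\cap Z'$.

Choose $i_0,j_0$ so that $\sum_i\omega_{ij_0}$ and $\sum_j\omega_{i_0j}$ are $O(\Omega/\Lambda)$, and put $\alpha=\ph_{i_0j_0}$. The angles along these two lines of squares are $\alpha+O(\Omega/\Lambda)$. These lines reach the boundary of $\cR$, so $|\alpha|\ll_Lu^2$. We have
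\[Y(c_{i+1,j_0})-Y(c_{ij_0})=\sin\alpha+b_{ij_0}\cos\alpha+O(\Omega/\Lambda).\]
By \eqref{eq-height}, the absolute values of the left sides sum to $O(\Omega(\cB))=O_L(u^{1/4})$. Their signed sum is $O_L(u^2)$, because of the trimming. The same argument applies to $d_{i_0j}$. Thus $\sum_i|b_{ij_0}|+\sum_j|d_{i_0j}|\ll\eta$, and
\[\sum_ib_{ij_0}=-n\tan\alpha+O(\Omega)+O_L(u^2),\qquad\sum_jd_{i_0j}=n'\tan\alpha+O(\Omega)+O_L(u^2).\]
By \eqref{eq-persist}, and since $\Lambda|\alpha|u^2\le u^{1/4}\Lambda^2\alpha^2+u^{15/4}$,
\[-\sum_{i,j}b_{ij}d_{ij}=-\sum_ib_{ij_0}\sum_jd_{i_0j}+O(\eta\Omega)\le(1+o(1))|\cR|\alpha^2+O(\eta\Omega)+O_L(u^{15/4}).\]
Finally, integrating $\nabla a$ vertically from the line of squares $j=j_0$ gives $\int_\cR|a-\alpha|\ll\Lambda\Omega$. Hence $|\cR|\alpha^2\le\int_\cR a^2+O(\eta\Omega)$, and \eqref{eq-common} follows.

There are $O(x^2u^{7/2})$ boxes $\cR$, and $x^2u^{29/4}=\delta u^{1/4}V$. So the errors in \eqref{eq-zone} and \eqref{eq-common} total $o(V)$. Each $\cR$ lies in one column slab and one row slab, so the terms $\frac12\int a^2$ in \eqref{eq-zone} make up for the terms $\int_\cR a^2$ in \eqref{eq-common}. Proposition \ref{p-short} now follows by inclusion and exclusion. \qed

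\section{Proof of Theorem \ref{thm-main}}\label{s-proof}
The upper bound follows from \eqref{eq-upper} and the axis-parallel packing.

For the lower bound, apply Proposition \ref{p-long} and its transpose, writing $x_1'$ for the total width of the long row slabs. The column tubes of the two families have disjoint interiors and avoid the short column slabs. The same is true of the row tubes and the short row slabs. Column tubes count only area in $E_1$, row tubes count only area in $E_2$, and the weight terms in their costs total $O(\ep V)$. By Proposition \ref{p-short}, none of the area they count lies in a zone. Therefore
\[W(x)+O(L^2)=|E|\ge\tfrac12C_*u^2(x_1+x_1')+(1-2\ep)\{x\}(x_2+x_2')-O(\ep V).\]
Both $x_1+x_2$ and $x_1'+x_2'$ equal $(1-O(\ep))x$. So for all sufficiently large $x$,
\[W(x)\ge\min\{2x\{x\},\,C_*V\}-O(\ep V).\]
Since $V\le x^{3/5}$ and $\ep$ was arbitrary, the theorem follows. \qed

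\begin{thebibliography}{9}
\bibitem{AB} M. Z. Arslanov and H. D. Bui, \emph{Note on ``Efficient packings of unit squares in a large square''}, Discrete Comput. Geom. \textbf{76} (2026), 805--812.
\bibitem{B1} H. D. Bui, \emph{Square packing with $O(x^{0.6})$ wasted area}, arXiv:2508.04603 (2025).
\bibitem{B2} H. D. Bui, \emph{Square packing with asymptotically smallest waste only needs good squares}, arXiv:2504.09489 (2025).
\bibitem{CG1} F. Chung and R. Graham, \emph{Packing equal squares into a large square}, J. Combin. Theory Ser. A \textbf{116} (2009), 1167--1175.
\bibitem{CG2} F. Chung and R. Graham, \emph{Efficient packings of unit squares in a large square}, Discrete Comput. Geom. \textbf{64} (2020), 690--699.
\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{On packing squares with equal squares}, J. Combin. Theory Ser. A \textbf{19} (1975), 119--123.
\bibitem{M} R. McClenagan, \emph{Optimally packing a large square by unit squares}, arXiv:2602.01484 (2026).
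\bibitem{RV} K. F. Roth and R. C. Vaughan, \emph{Inefficiency in packing squares with unit squares}, J. Combin. Theory Ser. A \textbf{24} (1978), 170--186.
\bibitem{WDL} S. Wang, T. Dong and J. Li, \emph{A new result on packing unit squares into a large square}, arXiv:1603.02368 (2016).
\end{thebibliography}
\end{document}
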